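\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\rm{(\roman{enumi})}}

\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\Gm}{\mathbb G_m}
\newcommand{\bC}{\mathbf C}\newcommand{\bK}{\mathbf K}\newcommand{\bI}{\mathbf I}
\newcommand{\sE}{\mathscr E}\newcommand{\sH}{\mathscr H}\newcommand{\sL}{\mathscr L}
\newcommand{\sR}{\mathscr R}\newcommand{\sT}{\mathscr T}\newcommand{\sP}{\mathscr P}
\newcommand{\dR}{\mathrm{dR}}\newcommand{\HK}{\mathrm{HK}}\newcommand{\an}{\mathrm{an}}
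\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\rank}{rank}\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Ranks in Kummer towers]{On the uniform boundedness of Mordell--Weil ranks in $p$-power Kummer towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the rank of an abelian variety over $\C(t)$ stops growing in the tower $\C(t^{1/p^n})$ at a level which depends only on $p$, the dimension and the number of bad places.
In particular, the ranks in the tower are bounded in terms of these three numbers.
\end{abstract}

\maketitle

\section{Introduction}

It is an old question whether the ranks of non-constant elliptic curves over $\C(t)$ are bounded.
The classical source of large ranks is the substitution $t\mapsto t^d$.
It produces, for instance, Shioda's curve $y^2=x^3+t^{360}+1$ of rank $68$ \cite{shioda92}.
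One is thus led to study an abelian variety $A$ over $\C(t)$ along the Kummer tower
$$K_d=\C(t^{1/d}),\qquad d\ge1.$$
Cohomology bounds the rank of $A(K_d)$ by a linear function of $d$, and in positive characteristic linear growth does occur \cite{shioda86}.

In characteristic zero, bounded ranks were found in special cases by Shioda \cite{shioda86}, Stiller \cite{stiller}, Fastenberg \cite{fastenberg}, Ulmer \cite{ulmer}, Berger \cite{berger} and Ulmer--Zarhin \cite{uz}.
Following Silverman \cite{silverman}, Ellenberg \cite{ellenberg} asked whether ranks are bounded in $p$-adic towers, and gave Galois-theoretic criteria for the tower $K_{p^n}$.
The recent preprint \cite{recent} proves finite generation theorems in abelian towers, including the Kummer tower of a given abelian variety.

Finite generation is a statement about one abelian variety at a time.
It leaves open whether special members of a fixed family acquire new points at higher and higher levels.
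If they did, the curves
$$y^2=x^3+a(t^d)x+b(t^d),\qquad \deg a,\ \deg b\le h,$$
could have unbounded ranks for a fixed $h$.
Uniform bounds are known for some special families, such as Heijne's bound $68$ for elliptic Delsarte surfaces \cite{heijne}, but we know of no earlier result for arbitrary families.

We settle this uniformity problem for $p$-power towers.
Theorem \ref{main} states that, given a prime $p$ and integers $g$, $r$, there is an integer $n_0$ with the following property:
an abelian variety of dimension $g$ over $\C(t)$ with at most $r$ bad places has no new points of infinite order at any level $d$ divisible by $p^{n_0}$.
Hence
$$\rank A\bigl(\C(t^{1/p^n})\bigr)\le c(p,g,r)\qquad\text{for all } n,$$
and similarly when $d$ is composed of primes from any fixed finite set (Corollary \ref{cor-rank}).
We also obtain a uniform result on the simple factors of superelliptic Jacobians (Corollary \ref{cor-jac}).
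The result has the same shape as Manin's bound \cite{manin69} for the $p$-primary torsion of elliptic curves.
We do not bound the primes dividing $d$, so uniformity over all $d$ is not proved here, and our $n_0$ is not effective.

As in Stiller's work, we attach to a point an inhomogeneous Picard--Fuchs equation and decompose it under the characters of $\mu_d$.
We then solve each component $p$-adically.
The solution is analytic outside small discs around the bad places, a phenomenon familiar from the stable reduction of Fermat curves \cite{cm}.
The residue theorem gives one linear relation among its polar parts for each character.
Since $A$ varies, we can assume nothing about its reduction at $p$ or its field of definition.
Instead, Hyodo--Kato theory shows that the polar parts depend on the character through the conjugates of boundedly many numbers in a $p$-adic cyclotomic field.
Artin's argument for the independence of characters, together with an inequality of Tate, shows that such functions cannot satisfy the relations.

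In \S2 we recall Manin's map and reduce the problem to a single algebraic family.
In \S3 we prove the $p$-adic statements that we need, the principal one being the independence result of \S3.4.
The main results are stated in \S4.1, and the rest of \S4 contains the proof.

\section{Abelian varieties in Kummer towers}

\subsection{New points}

Put $K=\C(t)$ and $K_d=\C(u)$ with $u^d=t$.
Let $A/K$ be an abelian variety of dimension $g$.
The space of {\em new points} of level $d$ is the summand
$$N_d(A)\subset A(K_d)\otimes\Q$$
on which $\mu_d$ acts through its faithful characters.
We have $A(K_d)\otimes\Q=\bigoplus_{e\mid d}N_e(A)$.

Suppose that $A$ extends to an abelian scheme over $U=\Gm-S$, where $\sharp S=r$, and let $U_d$ be the inverse image of $U$ in the $u$-line.
By $\rank A(K_d)$ we mean the rank modulo the points of the $K_d/\C$-trace.
It is at most the dimension of the first cohomology of $U_d$ with coefficients in the homology of the fibres, so
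\begin{equation}\label{trivial}
\rank A(K_d)\le 2g(r+1)d .
\end{equation}

\subsection{Manin's map}

We refer to \cite{manin63}, \cite{coleman}, \cite{chai} for the facts in this subsection.
Let $H$ be the Lie algebra of the universal vector extension of $A/U$.
It is the dual of $H^1_\dR(A/U)$, and is also $H^1_\dR(A^\vee/U)$.
Let $\Fil$ be the kernel of $H\to\Lie A$.
The invariant differential forms on $A$ are the sections of $H^\vee$ which annihilate $\Fil$.
We let $\theta=t\,d/dt$ act through the Gauss--Manin connection, which has regular singularities and rational exponents.

Lift $P\in A(K_d)$ to a section of the universal extension over $U_d$, and let $\ell$ be a local holomorphic logarithm of the lift.
Then
$$\eta=\theta\ell\in\Gamma(U_d,H)$$
is algebraic, and we say that it {\em represents} $P$.
Modulo $\theta\Gamma(U_d,\Fil)$, it depends only on $P$, additively and $\mu_d$-equivariantly.
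Up to a universal non-zero constant, the class of $\eta\,dt/t$ in
$$H^1_\dR(U_d,H)\subset H^2_\dR(A^\vee\times_UU_d)$$
is the Chern class of the rigidified line bundle defined by $P$.

Let $\sE_d$ be the $\C$-span of all these $\eta$, and $\sE'_d\subset\sE_d$ the sum of the eigenspaces of the faithful characters.
Every element of $N_d(A)$ has a representative in $\sE_d'$.

Suppose that $\sum_iL_i\omega_i=0$ in $H^\vee$, with invariant forms $\omega_i$ and $L_i\in K_d[\theta]$.
By the Leibniz rule, $\sum_iL_i\langle\ell,\omega_i\rangle$ is then an element of $K_d$, the same for every solution $\ell$ of $\theta\ell=\eta$.
The {\em theorem of the kernel} \cite{manin63}, \cite{chai} says that if all these elements vanish, then a non-zero multiple of $P$ comes from the $K_d/\C$-trace.

\begin{lemma}\label{kernel}
Let $A$ be semistable at $0$, let $d>1$, and let $\eta$ represent $P\in N_d(A)$.
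If $\theta\ell=\eta$ has a solution in $\Fil$ over some differential extension of $K_d$, then $P=0$.
\end{lemma}

\begin{proof}
By the theorem of the kernel, $P$ comes from the trace.
A generator of $\mu_d$ acts on the homology of the trace by the local monodromy at $0$.
This action is unipotent and of finite order, hence trivial.
So $P$ is fixed by $\mu_d$.
\end{proof}

\subsection{N\'eron differentials}

Choose a Galois covering $\pi\colon C\to\PP^1$ over which $A$ extends to a semi-abelian scheme $G$.
Consider the following condition on an invariant form $\omega$ of $A/K$.
\begin{itemize}
\item[(N)] As forms on $G$, $\omega/t$ is regular above $0$ and $\omega$ is regular above $\infty$.
At any other point of $C$, with local parameter $z$ and ramification index $\epsilon$, the form $z^{\epsilon-1}\omega$ is regular.
\end{itemize}

\begin{lemma}\label{basis}
If $A$ is semistable at $0$ and $\infty$ and has zero $K/\C$-trace, then its invariant forms have a $K$-basis satisfying {\rm(N)}.
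\end{lemma}

\begin{proof}
Let $\sL$ be the Galois-invariant part of $\pi_*\Lie G$.
If $v$ were a non-zero global section of $\sL$, then the $\exp(\lambda v)$, $\lambda\in\C$, would be uncountably many invariant holomorphic sections of $G$.
They are algebraic since $C$ is compact, and this contradicts the Lang--N\'eron theorem.
Hence $\sL^\vee=\bigoplus\mathcal O(n_i)$ with all $n_i\ge1$.
In each summand take a non-zero section vanishing at $0$.

At a point of $C$, $\Lie G$ has a basis of eigenvectors $e_i$ for the inertia group.
Then $\sL$ has a basis $z^{k_i}e_i$ with $0\le k_i<\epsilon$, and $k_i=0$ above a semistable place.
This gives (N).
\end{proof}

By a {\em formal solution} we mean a polynomial in the logarithm of a local parameter, with Puiseux series as coefficients.

\begin{lemma}\label{growth}
Let $\omega$ satisfy {\rm(N)} and let $\eta\in\sE_d$.
Let $\ell$ be a formal solution of $\theta\ell=\eta$ at a point above $s\in S$ {\rm(}resp.\ $0$, $\infty${\rm)}.
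Then the exponents of $t-s$ {\rm(}resp.\ $t$, $1/t${\rm)} occurring in $\langle\ell,\omega\rangle$ are $>-1$ {\rm(}resp.\ $\ge1$, $\ge0${\rm)}.
\end{lemma}

\begin{proof}
We may assume that $\eta$ represents a point $P$.
Work on a common covering of $C$ and the $u$-line, with local parameter $z$.
By regularity, $\ell$ converges, and its image in $\Lie G$ is a logarithm of $P$ plus a complex linear combination of periods.
A multiple of $P$ extends to a local section of $G$, so it has a holomorphic logarithm.
Each period is of the form $v_0+v_1\log z$ with holomorphic sections $v_0$, $v_1$ of $\Lie G$.
Now use (N).
\end{proof}

\subsection{Families}

\begin{definition}
A {\em prepared family} consists of:
\begin{enumerate}
\item a smooth irreducible affine variety $T$ over $\C$, with units $s_1,\dots,s_r$ $(r\ge1)$ whose differences are units;
\item an abelian scheme $A$ over $U=\Gm\times T-\bigcup_i\{t=s_i\}$;
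\item invariant forms $\omega_1,\dots,\omega_g$ and monic operators $L_1,\dots,L_g\in\mathcal O(U)[\theta]$.
\end{enumerate}
For every $x\in T(\C)$, we require that the abelian variety $A_x/K$ be semistable at $0$ and $\infty$, that the $\omega_i$ be a $K$-basis of its invariant forms satisfying (N), and that $L_i$ be the monic operator of least order annihilating $\omega_i$.
\end{definition}

Fix a prime $p$.
We call a collection of abelian varieties over $K$ {\em $p$-bounded} if there is $n_0$ such that $N_d(A)=0$ for all its members $A$ and all $d$ divisible by $p^{n_0}$.

\begin{proposition}\label{reduction}
Suppose that every prepared family is $p$-bounded.
Then, for any $g$ and $r$, the abelian varieties of dimension $g$ with at most $r$ bad places form a $p$-bounded collection.
\end{proposition}

\begin{proof}
Replacing $A$ by $(A\times A^\vee)^4$, we may assume it principally polarized.
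The Galois coverings $C\to\PP^1$ defined by $A[3]$ have bounded degree and at most $r$ branch points, so they form a family of finite type.
The abelian variety $A$ is determined by an equivariant morphism from $C$ to the Satake compactification of the moduli space with level $3$ structure.
The degree of this morphism for the ample Hodge bundle is bounded by the Arakelov inequality \cite{faltings}, \cite{deligne87}.
Hence all our $A$ are fibres of one abelian scheme over an open subscheme of $\PP^1\times T$, with $T$ of finite type.

By noetherian induction, we may assume $T$ irreducible and replace it by any variety dominating it.
Consider the geometric generic fibre, whose constant field is abstractly isomorphic to $\C$.
It becomes semistable at $0$ and $\infty$ when $t$ is replaced by some $t^{1/m}$.
This is harmless, as new points of level $d$ become new points of level $d/\gcd(d,m)$.
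Up to isogeny, the fibre is now the product of a constant abelian variety and one with zero trace.
The constant factor has no new points for $d>1$, so we discard it.
Choose the $\omega_i$ by Lemma \ref{basis}, and add to $S$ the poles in $\Gm$ of the coefficients of their minimal operators.
Spreading out these data, together with $C$ and $G$, gives a prepared family.
\end{proof}

\section{$p$-adic estimates}

We fix an isomorphism $\C\simeq\C_p$ and normalize $|p|=1/p$.
Let $F\subset\C_p$ be the completion of the maximal unramified extension of $\Q_p$, and put $F_n=F(\mu_{p^n})$.
For $c\in\Z_p^*$, let $\sigma_c$ be the automorphism of $F_n/F$ acting on $\mu_{p^n}$ by the $c$-th power.

\subsection{The Gauss--Manin connection}

Fix a prepared family.
For $x\in T(\C_p)$, the {\em skeleton} of $U_x$ is the set of Gauss points $\xi$ of discs centred at $0$ or at some $s_i(x)$.
Let $\sH(\xi)$ be the completion of $\C_p(t)$ at $\xi$, and put
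$$\delta(\xi)=\min\bigl(1,|t/s_1-1|_\xi,\dots,|t/s_r-1|_\xi\bigr).$$

\begin{lemma}\label{GM}
There is $C_0\ge1$ such that, for every $x$ and every $\xi$ in the skeleton of $U_x${\rm :}
\begin{enumerate}
\item $\theta$ has operator norm at most $C_0/\delta(\xi)$ for some norm on $H\otimes\sH(\xi)$;
\item if $\theta^m+\sum_{i<m}l_i\theta^i$ is one of $L_1,\dots,L_g$, then $|l_i|_\xi\le(C_0/\delta(\xi))^{m-i}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a smooth projective compactification $\overline T$, with normal crossing boundary, over which $(\PP^1;0,\infty,s_1,\dots,s_r)$ extends to a stable marked curve $\overline U$.
The variety $\overline U$ is normal.
Away from the nodes, which have codimension at least two, it is smooth with normal crossing boundary.
There $H$ has a logarithmic extension \cite{deligne70}; let $\overline H$ be its direct image on $\overline U$.
This coherent sheaf is stable under the line bundle $\sT$ of relative logarithmic vector fields.

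The dual of $\sT$ is generated by the global sections $dt/t$ and $dt/(t-s_i)$.
For a relative vector field $\partial$, put
$$N(\partial)=\max_i\bigl(|\partial t/t|,\ |\partial t/(t-s_i)|\bigr).$$
At a point $\xi$ of a skeleton, $N(\partial)$ is the operator norm of $\partial$ on $\sH(\xi)$, and $N(\theta)=\delta(\xi)^{-1}$.

Cover $\overline U^{\an}$ by finitely many affinoids on which $\sT$ has a generator $\partial$ and $\overline H$ has generators $h_i$.
Write $\partial h_i=\sum_jm_{ij}h_j$.
The functions $|m_{ij}|$ and $N(\partial)^{\pm1}$ are bounded on these affinoids.
So (i) holds for the quotient norm defined by the $h_i$.

The same bound holds on the submodule of $H^\vee$ generated by any $\omega_k$.
Then (ii) follows from the theorem of Christol--Dwork \cite[Theorem 6.5.3]{kedlaya}: if $\max_i|l_i|^{1/(m-i)}$ exceeds the norm of $\theta$ on the field, it equals the spectral radius of $\theta$ on this cyclic module.
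\end{proof}

\subsection{Chern classes}

We use the overconvergent Hyodo--Kato isomorphism of Grosse-Kl\"onne \cite{gk} and Colmez--Nizio\l\ \cite{cn} in the following form.
For quasi-compact smooth dagger varieties $\Omega$ over $\C_p$, there are finite-dimensional $F$-vector spaces $H^i_\HK(\Omega)$ and isomorphisms
$$H^i_\HK(\Omega)\otimes_F\C_p\simeq H^i_\dR(\Omega),$$
both functorial in $\Omega$.

\begin{lemma}\label{chern}
Let $Z$ be a smooth quasi-projective variety over $\C_p$, and $\Omega$ a quasi-compact open dagger subvariety of $Z^\an$.
If Chern classes of line bundles on $Z$ are linearly independent over $F$ in $H^2_\dR(\Omega)$, then they are so over $\C_p$.
\end{lemma}

\begin{proof}
The hyperplane class of $\PP^N$ lies in $\lambda H^2_\HK(\PP^N)$ for some $\lambda\in\C_p^*$.
Linear embeddings show that one $\lambda$ works for all $N$.
Every line bundle on $Z$ is a difference of very ample ones, so all the Chern classes lie in $\lambda H^2_\HK(\Omega)$.
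\end{proof}

\subsection{Cyclotomic functions}

Let $n\ge\kappa\ge2$ and $q=p^{n-\kappa}$.
Let $j_1$ and $\Delta$ be integers of $p$-adic valuation $0$ and $\kappa$, respectively.
For $y\in F_n$, define
$$\hat y\colon\Z/q\Z\longrightarrow\C_p,\qquad \hat y(i)=\sigma_{j_1+\Delta i}(y).$$
A {\em cyclotomic function of rank $\le R$} is a $\C_p$-linear combination of $R$ such functions.
We write $\|\cdot\|$ for the supremum norm.

The group $\Gamma=1+p^\kappa\Z_p$ acts transitively on $\Z/q\Z$ by $c\cdot i=ci+(c-1)j_1/\Delta$, and $\widehat{\sigma_cy}(i)=\hat y(c\cdot i)$.
For a power $\beta$ of $p$, the element $\gamma_\beta=1+\Delta\beta/j_1$ satisfies
\begin{equation}\label{shift}
\gamma_\beta\cdot i\equiv i+\beta\pmod{p^\kappa\beta}.
\end{equation}

\begin{lemma}\label{window}
Let $f$ be cyclotomic of rank $\le R$, and let $p^a\ge R$.
On an arithmetic progression whose difference is a power of $p$, the maximum of $|f|$ is attained among any $p^a$ consecutive terms.
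\end{lemma}

\begin{proof}
The progression is an orbit of some $\gamma=\gamma_\beta$.
Let $V$ be the space of functions on it spanned by the $R$ given functions $\hat y$.
Extend $\sigma_\gamma$ to a continuous automorphism $\sigma$ of $\C_p$.
Then $V$ is stable under $f\mapsto\sigma\circ f\circ\gamma^{-1}$, and $\sigma$ acts trivially on the residue field.
Hence the reduction of the unit ball of $V$ is a $\gamma$-stable space of $\overline{\mathbb F}_p$-valued functions, of dimension at most $R$.
On it $\gamma$ is unipotent, so $\gamma^{p^a}=1$.
Any $p^a$ consecutive terms meet every orbit of $\gamma^{p^a}$.
\end{proof}

Now let all these data depend on an index $\nu$, with $\kappa\to\infty$ and $q\to\infty$.
Limits are taken along a non-principal ultrafilter.
Let $\bC$ (resp.\ $\bK$, $\bK_0$) be the complete valued field of bounded sequences in $\C_p$ (resp.\ $F_n$, $F_\kappa$) modulo those tending to $0$.
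Let $\bI$ and $\mathbf\Gamma$ be the ultraproducts of the sets $\Z/q\Z$ and of the groups $\Gamma$.

The map $y\mapsto\hat y$ embeds $\bK$ in the ring of functions $\bI\to\bC$, and sends $\bK_0$ isometrically into the constants.
Let $\sR$ be the $\bC$-span of its image.

\begin{lemma}\label{tate}
There is $C_1\ge1$, depending only on $p$, such that the following hold.
\begin{enumerate}
\item $\sR=\bK\otimes_{\bK_0}\bC$.
\item The limit of a bounded sequence of cyclotomic functions of bounded rank lies in $\sR$.
\item For $\gamma\in\mathbf\Gamma$, every eigenvalue $\lambda\ne1$ of $\gamma$ on $\sR$ satisfies $|\lambda-1|\ge1/C_1$.
Moreover, $(\gamma-1)^2$ and $\gamma-1$ have the same kernel on $\sR$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Tate \cite[\S3.1]{tate}, there is $C_1$ such that
$$|y-\mathrm t_m(y)|\le C_1|\sigma_cy-y|\qquad(y\in F_n)$$
for all $n\ge m\ge2$ and all generators $c$ of $1+p^m\Z_p$, where $\mathrm t_m$ is the normalized trace to $F_m$.
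Hence $\bK^{\mathbf\Gamma}=\bK_0$.
Also, each $\gamma\in\mathbf\Gamma$ gives a stable $\bK_0$-linear decomposition $\bK=\bK^\gamma\oplus\bK'$, with $|y|\le C_1|\gamma y-y|$ on $\bK'$.

(i) Take a shortest relation $\sum\varphi_l\hat y_l=0$ in which the $\varphi_l\in\bC$ are independent over $\bK_0$ and $y_1=1$.
Applying all $\gamma-1$, we find that every $y_l$ lies in $\bK_0$, which is absurd.

(ii) Write the functions as $\sum\varphi_l\hat y_l$, with the $y_l$ orthogonal over the discretely valued field $F_\kappa$ and $|p|\le|y_l|\le1$.
The limits of the $y_l$ are independent over $\bK_0$.
If the $\varphi_l$ were unbounded, division by the largest one would give a relation contradicting (i).

(iii) The second assertion holds because $\gamma-1$ is injective on $\bK'\otimes\bC$.
An eigenvector with $\lambda\neq1$ lies in $V\otimes\bC$ for a smallest finite-dimensional subspace $V\subset\bK'$, and this $V$ is $\gamma$-stable.
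On $V$, the operator $(\gamma-1)^{-1}$ has norm at most $C_1$, which bounds its eigenvalues.
\end{proof}

\subsection{Independence of exponential polynomials}

We keep the sequence of data of \S3.3.

\begin{proposition}\label{indep}
Fix integers $r$, $E$, $R$.
For each $\nu$, let $\tau_1,\dots,\tau_r\in\C_p^*$, and let $y_{\alpha,e}$ $(1\le\alpha\le r,\ 0\le e<E)$ be cyclotomic functions of rank $\le R$, not all zero.
Put $M_\alpha=\max_e\|y_{\alpha,e}\|$, and suppose that
\begin{equation}\label{separation}
q\,\bigl|(\tau_\alpha/\tau_{\alpha'})^q-1\bigr|\longrightarrow\infty\qquad(\alpha\ne\alpha').
\end{equation}
Then there is no sequence $\varepsilon_\nu\to0$ such that
\begin{equation}\label{approx}
\Bigl|\sum_{\alpha,e}\tau_\alpha^i\,i^e\,y_{\alpha,e}(i)\Bigr|\le\varepsilon_\nu\max_\alpha|\tau_\alpha|^iM_\alpha\qquad(0\le i<q).
\end{equation}
\end{proposition}

\begin{proof}
Suppose that \eqref{approx} holds.
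We identify $\Z/q\Z$ with the integers in $[0,q)$.
A {\em long interval} $J\subset\bI$ is an ultraproduct of intervals whose lengths are at least a fixed positive multiple of $q$.

\smallskip
{\em Step 1: passage to the limit.}
Discard the indices with $M_\alpha=0$.
The functions $\log(|\tau_\alpha|^iM_\alpha)$ are affine in $i$, so one of them is the largest on a subinterval of $[0,q]$ of length at least $q/r$.
Say it is the first. After division, we may assume $\tau_1=1$ and $M_1=1$.

Each of the other functions is either bounded at both ends of this subinterval, or tends to $-\infty$ uniformly on its middle third.
In the first case, $M_\alpha^{\pm1}$ and $|\tau_\alpha|^{\pm q}$ are bounded, and $i\mapsto\tau_\alpha^i$ has a limit $\chi_\alpha\colon\bI\to\bC^*$.
By Lemma \ref{tate} (ii), we obtain a non-zero formal expression
$$w=\sum_{\alpha\in\Lambda}w_\alpha\in\bigoplus_\alpha\sR[X]\chi_\alpha$$
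which vanishes on a long interval $J$ when $X$ is evaluated at $i$.

Among all such pairs $(w,J)$, choose one with $\sharp\Lambda$ minimal.
After dividing again, we may assume that $1\in\Lambda$ and $\tau_1=1$.
We are also free to multiply each $\tau_\alpha$ by a $q$-th root of unity $\zeta$, since $i\mapsto\zeta^i$ is cyclotomic of rank one.

We shall use the following remark.
\begin{itemize}
\item[$(*)$] Let $\gamma$ act semilinearly on a $\bK$-vector space.
Let $v\ne0$ be a $\bK$-linear combination of $L$ vectors fixed by $\gamma$.
Then there is an operator $\sP=\sum_{l<L}z_l\gamma^l$, $z_l\in\bK$, such that $\sP v$ is non-zero and fixed by $\gamma$.
\end{itemize}
Indeed, divide $v$ by one of its non-zero coefficients.
Either the result is fixed, or $\gamma-1$ sends it to a shorter non-zero combination.

\smallskip
{\em Step 2: choice of a shift.}
Suppose that $\sharp\Lambda\ge2$.
We construct $\gamma=\gamma_\beta$, with $|\beta|\to0$, and a partition $\Lambda=\Lambda_1\sqcup\Lambda_2$ into non-empty sets, with the following properties.
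The map $\gamma$ multiplies $\chi_\alpha$ by $\lambda_\alpha=\lim\tau_\alpha^\beta$.
We have $\lambda_\alpha=1$ for $\alpha\in\Lambda_1$, while $\lambda_\alpha^{-1}$ is not an eigenvalue of $\gamma$ on $\sR$ for $\alpha\in\Lambda_2$.

{\em Case A: $\lim\tau_\alpha^q\neq1$ for some $\alpha\in\Lambda$.}
Let $\Lambda_2$ be the set of these $\alpha$.
Write $w$ as a $\bK$-linear combination of $L$ terms $\varphi X^e\chi_\alpha$ with $\varphi\in\bC$.
Take $\beta=q/p^M$, with $M$ a fixed integer so large that $L\beta$ is less than half the length of $J$.
By \eqref{shift}, $\gamma$ is the translation by $\beta$, and it may be applied $L$ times to the left half of $J$ without leaving $J$.

For $\alpha\in\Lambda_1$ we have $\lambda_\alpha^{p^M}=1$, and a change of $\tau_\alpha$ by a root of unity makes $\lambda_\alpha=1$.
For $\alpha\in\Lambda_2$ we have $\lambda_\alpha^{p^M}\ne1$, whereas $\gamma^{p^M}=1$ on $\sR$.

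{\em Case B: $\lim\tau_\alpha^q=1$ for all $\alpha\in\Lambda$.}
Let $m$ be the integer part of the least valuation of the numbers $\tau_\alpha^q-1$.
Then $m\to\infty$, and $q/p^m\to\infty$ by \eqref{separation}.
Fix $M\ge2$ with $p^M>C_1$, and take $\beta=qp^{M-m}$.
After changing the $\tau_\alpha$ by roots of unity, we have
$$\tau_\alpha^\beta=\exp\bigl(p^{M-m}\log\tau_\alpha^q\bigr).$$
Thus $|\lambda_\alpha-1|\le p^{-M}$ for all $\alpha$, and the set $\Lambda_2=\{\alpha\mid\lambda_\alpha\ne1\}$ is non-empty.
The condition on eigenvalues follows from Lemma \ref{tate} (iii).

The functions $\chi_\alpha$ and $i$ are constant on the classes modulo $\beta p^{m'}$ whenever $m'\to\infty$.
So $\chi_\alpha\circ\gamma=\lambda_\alpha\chi_\alpha$ by \eqref{shift}.
Moreover, for $m'=\lfloor m/2\rfloor$, each such class meets $J$ in an unbounded number of consecutive terms, and on it $w$ agrees with an element of $\sR$.
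By Lemma \ref{window}, $w$ vanishes on all of $\bI$.
So in this case $\gamma$ may be applied without restriction.

\smallskip
{\em Step 3: elimination.}
Write $w=w'+w''$ according to the partition.
Since $|\beta|\to0$, the map $\gamma$ fixes $X$.
By $(*)$, there is $\sP$ such that $\sP w'$ is non-zero and fixed by $\gamma$.
Then $(\gamma-1)\sP w''=(\gamma-1)\sP w$ vanishes on a long interval.
By minimality, it is zero as a formal expression.
Every coefficient $y\in\sR$ of $\sP w''$ therefore satisfies $\lambda_\alpha\,y\circ\gamma=y$ for some $\alpha\in\Lambda_2$, and so $\sP w''=0$.
But then $\sP w'$ vanishes on a long interval, contrary to minimality.

\smallskip
{\em Step 4: polynomials.}
We are left with $\sharp\Lambda=1$, that is, with a non-zero $w=\sum_{e\le e_0}y_eX^e\in\sR[X]$ vanishing on $J$.
Apply Lemma \ref{window} to the classes modulo a power of $p$ close to $\sqrt q$.
It shows that $w$ vanishes on $\bI$.

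Choose a non-zero polynomial $w$ vanishing on $\bI$ of least degree $e_0$; then $e_0\ge1$.
By \eqref{shift}, $\gamma=\gamma_1$ sends $X$ to $X+1$.
By $(*)$, we may assume that $y_{e_0}\ne0$ is fixed by $\gamma$.
Then $(\gamma-1)w$ has smaller degree, so it is zero.
In particular,
$$(\gamma-1)y_{e_0-1}=-e_0\,y_{e_0}.$$
This contradicts the last assertion of Lemma \ref{tate} (iii).
\end{proof}

\section{Ranks in Kummer towers}

\subsection{Main results}

\begin{theorem}\label{main}
For every prime $p$ and all integers $g$, $r$, there is an integer $n_0=n_0(p,g,r)$ with the following property.
If $A$ is an abelian variety of dimension $g$ over $\C(t)$ with at most $r$ places of bad reduction, then $N_d(A)=0$ for every $d$ divisible by $p^{n_0}$.
\end{theorem}

Before turning to the proof, we draw three consequences.

\begin{corollary}\label{cor-rank}
Let $\Sigma$ be a finite set of primes.
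There is a constant $c(\Sigma,g,r)$ such that
$$\rank A\bigl(\C(t^{1/d})\bigr)\le c(\Sigma,g,r)$$
for all $A$ as in Theorem \ref{main} and all $d$ whose prime factors lie in $\Sigma$.
\end{corollary}

\begin{proof}
Put $d_0=\prod_{p\in\Sigma}p^{n_0(p,g,r)}$.
Then $A(K_d)\otimes\Q\subset A(K_{d_0})\otimes\Q$, and we apply \eqref{trivial}.
\end{proof}

\begin{corollary}
Fix $\Sigma$ and $h$.
The ranks over $\C(t)$ of the non-constant elliptic curves
$$y^2=x^3+a(t^d)x+b(t^d)$$
are bounded, as $a$, $b$ run through the polynomials of degree at most $h$, and $d$ through the integers with prime factors in $\Sigma$.
\end{corollary}

\begin{proof}
For $d=1$, the curve has at most $3h+1$ bad places.
\end{proof}

\begin{corollary}\label{cor-jac}
Given $p$, $g$ and $h$, there is $n_1$ with the following property.
Let $f$ be a non-constant complex polynomial of degree at most $h$, and let $p^{n_1}\mid d$.
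Then the part of the Jacobian of $y^d=f(x)$ on which $\mu_d$ acts through faithful characters has no simple factor of dimension at most $g$.
\end{corollary}

\begin{proof}
Let $B$ be such a factor.
Let $A$ be the Weil restriction of the constant abelian variety $B$ along $t=f(x)$.
It has dimension at most $gh$ and at most $h$ bad places.
The group $A(K_d)$ consists of the morphisms to $B$ from the smooth projective model of $y^d=f(x)$.
Hence $N_d(A)\ne0$.
\end{proof}

\subsection{Solutions outside small discs}

By Proposition \ref{reduction}, it suffices to treat a prepared family.
Suppose that it is not $p$-bounded.
Then there is a sequence of fibres $A=A_x$, levels $d=p^nd'$ with $p\nmid d'$ and $n\to\infty$, and non-zero points $P\in N_d(A)$.
We omit the index $\nu$ of the sequence, and write $U$ and $S$ for the data of the fibre.
We pass to subsequences freely.

We may assume that each of the sequences $p^n|s_i/s_{i'}-1|$ is either bounded or tends to infinity.
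Boundedness is an equivalence relation on $S$.
Choose a representative $s_\alpha$ in each class.
Fix an integer $b\ge2$, independent of $\nu$, such that $p^{b-2}$ is at least $C_0$ and at least all the bounded sequences.
Put $\varpi=p^{-1/(p-1)}$.
Using the coordinate $w$ given by
$$t=s_\alpha\exp(p^{n-b}w),$$
define
$$D_\alpha=\{|w|<\varpi\},\qquad D'_\alpha=\{|w|\le\varpi/p\},\qquad W=\PP^1-\bigcup\nolimits_\alpha D'_\alpha .$$
For large $\nu$, the discs $D_\alpha$ are disjoint, $D'_\alpha$ contains the class of $s_\alpha$, and $0,\infty\in W$.
On $W$ we have $\delta(\xi)>p^{b-2-n}$, so that
\begin{equation}\label{dominant}
C_0/\delta(\xi)<p^n=|j/d|\qquad\text{for all $j$ prime to $p$}.
\end{equation}

\begin{lemma}\label{invert}
Let $a=j/d$ with $p\nmid j$.
Then $\theta+a$ is bijective on the analytic sections of $H$ over $W\cap\Gm$, over each annulus $D_\alpha-D_\alpha'$, and over each circle $|w|=\rho\in p^\Q$ in such an annulus.
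\end{lemma}

\begin{proof}
Each of these spaces is an increasing union of affinoids whose Shilov boundaries lie in the skeleton.
The maximum over the boundary of the norms of Lemma \ref{GM} (i) is a Banach norm on the sections.
By \eqref{dominant}, the series $\sum_k(-\theta)^k/a^{k+1}$ converges for this norm.
\end{proof}

Write $\eta\in\sE'_d$ as $\sum_ju^j\eta_j$, with $\eta_j\in\Gamma(U,H)$, where $0<j<d$ and $j$ is prime to $d$.
Put
$$\ell_j=(\theta+j/d)^{-1}\eta_j,\qquad \ell_\eta=\sum\nolimits_ju^j\ell_j .$$
Thus $\theta\ell_\eta=\eta$ above $W\cap\Gm$.

From now on, $\eta$ is a fixed representative of $P$.
By Lemma \ref{kernel}, $\ell_\eta$ is not a section of $\Fil$.
So we may fix $\omega\in\{\omega_1,\dots,\omega_g\}$ such that the functions
$$f_j=\langle\ell_j,\omega\rangle$$
are not all zero.
Let $L$ be the operator attached to $\omega$, let $m$ be its order, and put $E=rm$.

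\begin{lemma}\label{residue}
The function $f_j$ is analytic on $W$ and vanishes at $0$ and $\infty$.
In particular, the residues of $f_j\,dt/t$ along the annuli $D_\alpha-D'_\alpha$ have sum zero.
\end{lemma}

\begin{proof}
Near $0$ and $\infty$, the section $\eta_j$ lies in a $\theta$-stable extension of $H$.
So do all the terms of the series defining $\ell_j$, and hence $\ell_j$ is meromorphic there.
Apply Lemma \ref{growth} to $u^j\ell_j$.
The orders of $f_j$ at $0$ and $\infty$ are at least $1-j/d$ and $j/d$, respectively, and both numbers are positive.
\end{proof}

\subsection{Size of the polar parts}

Choose integers $k\to\infty$ so slowly that, with
$$\kappa=b+k,\qquad q=p^{n-\kappa},\qquad\Delta=d'p^\kappa=d/q,$$
we have $q\to\infty$ and
\begin{equation}\label{apart}
q\,|s_\alpha/s_{\alpha'}-1|\longrightarrow\infty\qquad(\alpha\ne\alpha').
\end{equation}
Choose $j_1$ prime to $d$, with $0<j_1<\Delta$, such that $f_j\ne0$ for at least one of the indices
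$$j=j_1+\Delta i,\qquad 0\le i<q .$$
Below, $j$ and $i$ are always related in this way.

Fix $u_\alpha$ with $u_\alpha^d=s_\alpha$, and put $v=u/u_\alpha$.
The open subset
$$X_\alpha=\{\,|v-1|<1,\ v^{d'p^b}=\exp w,\ |w|<\varpi\,\}$$
of the $u$-line is a $\mu_{p^b}$-torsor over $D_\alpha$.
On it we have $u^j=v^{j_1}u_\alpha^j\exp(p^kiw)$.
Define numbers $h_{\alpha,e}(i)$ by the Laurent expansion on $D_\alpha-D_\alpha'$:
\begin{equation}\label{polar}
u_\alpha^j\exp(p^kiw)f_j\equiv\sum_{e\ge0}h_{\alpha,e}(i)\,w^{-e-1}\pmod{\mathcal O(D_\alpha)} .
\end{equation}
They are not all zero, for otherwise each $f_j$ would extend to $\PP^1$ and vanish.
Since $dt/t=p^{n-b}dw$, Lemma \ref{residue} gives
\begin{equation}\label{relation}
\sum_\alpha u_\alpha^{-j}\sum_{e\ge0}\frac{(-p^ki)^e}{e!}\,h_{\alpha,e}(i)=0\qquad(0\le i<q).
\end{equation}

\begin{proposition}\label{size}
For all $\alpha$, $i$ and $e$, we have
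$$|h_{\alpha,e}(i)/e!|\le p^E\max_{e'<E}|h_{\alpha,e'}(i)/e'!| .$$
\end{proposition}

\begin{proof}
Put $a=j/d$, $L_a=u^{-j}\circ L\circ u^j$ and $Q=\prod_{s\in S}(t-s)$.
Since $L$ is Fuchsian, $Q^mL_a$ has polynomial coefficients.
Since $L\omega=0$, the function $L_af_j$ is rational and regular on $U$.
It can also be computed from a formal solution at a point above $s\in S$.
So Lemma \ref{growth} shows that $Q^mL_af_j$ has no pole in $S$.

Write $f_j=f^-+f^+$, where $f^+$ is analytic on $D_\alpha$, and $f^-$ is analytic on $\PP^1-D_\alpha'$ and vanishes at $\infty$.
Then
$$B=Q^mL_af^-=Q^mL_af_j-Q^mL_af^+$$
extends analytically to $D_\alpha$.

Let $|\cdot|_\rho$ be the Gauss norm on $|w|=\rho$, for $\varpi/p<\rho<\varpi$.
By Lemma \ref{GM} (ii) and \eqref{dominant}, the operator $L_a-a^m$ has norm less than $|a|^m$.
Therefore
$$|f^-|_\rho=|a|^{-m}\,|Q|_\rho^{-m}\,|B|_\rho .$$
As $|B|_\rho$ and $\rho^r/|Q|_\rho$ are non-decreasing in $\rho$, so is $\rho^E|f^-|_\rho$.

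Now $|f^-|_\rho$ is the distance from $f_j$ to $\mathcal O(D_\alpha)$, and this distance is unchanged on multiplying by the unit $\exp(p^kiw)$.
Hence
$$\max_e|h_{\alpha,e}(i)|\,\rho^{E-e-1}$$
is non-decreasing in $\rho$.
Unless it is zero, the maximum can therefore be attained only for $e<E$.
Let $\rho\to\varpi$, and use $\varpi^e\le|e!|\le1$ and $\varpi\ge1/p$.
\end{proof}

\subsection{Dependence on the character}

\begin{proposition}\label{rank}
Each function $i\mapsto h_{\alpha,e}(i)$ is cyclotomic of rank at most
$$R=2g(r+1)p^b .$$
\end{proposition}

\begin{proof}
Let $Z\subset\sE'_d$ be the span of the conjugates $\zeta^*\eta$, $\zeta\in\mu_d$.
For $\eta'\in Z$, consider $\langle\ell_{\eta'},\omega\rangle$ on the part of $X_\alpha$ above $D_\alpha-D_\alpha'$.
Take its component in the $\mu_{p^b}$-eigenspace of $v^{j_1}$, and divide it by $v^{j_1}$.
Let $h(\eta')$ be the polar part of the resulting Laurent series in $w$.
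The map $h$ is linear, and $h(u^j\eta_j)$ is the right-hand side of \eqref{polar}.

The formal solutions of $\theta\ell=\eta'$ at the points above $S$ have positive $p$-adic radius of convergence, because the exponents are rational \cite{clark}.
Fix $\rho\in p^\Q$ with $\varpi/p<\rho<\varpi$.
From the disc $|w|\le\rho$, remove open discs around the points of $S$.
Take them so small that these solutions, for all $\eta'\in Z$, converge on larger discs.
Let $Y\subset X_\alpha$ be the inverse image of what remains, regarded as a dagger affinoid.
Write $[\eta']$ for the class of $\eta'dt/t$ in $H^1_\dR(Y,H)$.

\smallskip
{\em (a) If $[\eta']=0$, then $h(\eta')=0$.}
Write $\eta'=\theta\ell$ with $\ell$ overconvergent on $Y$.
We may assume that $\ell$, like $\eta'$, has no $\mu_p$-invariant component.
Then $\ell=\ell_{\eta'}$ above the circle $|w|=\rho$, by Lemma \ref{invert}.
On an annulus bordering a removed disc, $\ell$ is one of the formal solutions, since these already form an affine space of dimension $2g$.
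So by Lemma \ref{growth}, the Laurent series $\langle\ell,\omega\rangle$ has no negative powers of $t-s$.
Hence $\langle\ell,\omega\rangle$ extends analytically above the whole disc $|w|\le\rho$, and $h(\eta')=0$.

\smallskip
{\em (b) The classes $[\eta']$ span a space of dimension at most $R$.}
They come from the cohomology of the part of $X_\alpha$ above $D_\alpha-S$.
More precisely, they come from the eigenspaces of the functions $v^{j'}$ with $0<j'<p^b$ and $p\nmid j'$.
Such an eigenspace is the cokernel of $\theta+j'/d$ on $\Gamma(D_\alpha-S,H)$.

Apply the Mayer--Vietoris sequence to the covering of $U^\an$ by $W\cap\Gm$ and the punctured discs.
By Lemma \ref{invert}, this cokernel is a direct summand of the $j'$-th eigenspace of $H^1_\dR(U_d^\an,H)$.
Algebraic and analytic de Rham cohomology agree here, by Kiehl's theorem \cite{kiehl} applied to $A^\vee\times_UU_d$.
So this eigenspace has dimension at most $2g(r+1)$.

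\smallskip
{\em (c) Rationality.}
Among the $\zeta^*\eta$, choose $\eta^{(1)},\dots,\eta^{(R')}$ whose classes form a basis of the span, so that $R'\le R$.
By the Leray spectral sequence, $H^1_\dR(Y,H)$ injects into $H^2_\dR$ of the quasi-compact dagger variety $A^\vee\times_UY$.
Up to a common factor, the classes $[\zeta^*\eta]$ are rational multiples of Chern classes.
So Lemma \ref{chern} gives
$$[\zeta^*\eta]=\sum_lc_l(\zeta)[\eta^{(l)}],\qquad c_l(\zeta)\in F .$$

Write $\zeta=\zeta'\zeta''$ with $\zeta'\in\mu_{d'}\subset F$ and $\zeta''\in\mu_{p^n}$, and put
$$y_l=\frac1d\sum_{\zeta\in\mu_d}(\zeta')^{-j_1}(\zeta'')^{-1}c_l(\zeta)\ \in F_n .$$
We have $u^j\eta_j=d^{-1}\sum_\zeta\zeta^{-j}\zeta^*\eta$ and $j\equiv j_1\pmod{d'}$.
Hence $[u^j\eta_j]=\sum_l\sigma_j(y_l)[\eta^{(l)}]$.
By (a),
$$h(u^j\eta_j)=\sum_l\hat y_l(i)\,h(\eta^{(l)}),$$
and it remains to compare the coefficients of $w^{-e-1}$.
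\end{proof}

\subsection{End of the proof}

Put
$$\tau_\alpha=u_\alpha^{-\Delta},\qquad y_{\alpha,e}=u_\alpha^{-j_1}\frac{(-p^k)^e}{e!}\,h_{\alpha,e},\qquad M_\alpha=\max_{e<E}\|y_{\alpha,e}\| .$$
Then $\tau_\alpha^q=s_\alpha^{-1}$, so \eqref{separation} follows from \eqref{apart}.
By Proposition \ref{rank}, the $y_{\alpha,e}$ are cyclotomic of rank at most $R$.
The integers $R$ and $E$ do not depend on $\nu$.

Proposition \ref{size} gives
$$\|y_{\alpha,e}\|\le p^{E-k}M_\alpha\qquad(e\ge E).$$
In particular, the $M_\alpha$ are not all zero.
The relation \eqref{relation} now implies
$$\Bigl|\sum_\alpha\sum_{e<E}\tau_\alpha^i\,i^e\,y_{\alpha,e}(i)\Bigr|\le p^{E-k}\max_\alpha|\tau_\alpha|^iM_\alpha\qquad(0\le i<q).$$
Since $k\to\infty$, this contradicts Proposition \ref{indep}.
Hence every prepared family is $p$-bounded, and Theorem \ref{main} is proved. \qed

\begin{remark}
The proof compares many characters of $\mu_d$ which agree on the covering group $\mu_{p^b}$ of $X_\alpha/D_\alpha$ and on $\mu_{d'}$.
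Such characters exist only when a high power of $p$ divides $d$.
The argument therefore says nothing about squarefree levels.
By Corollary \ref{cor-rank}, a uniform bound for the ranks in the whole Kummer tower would follow from a bound, in terms of $g$ and $r$, for the primes dividing a level $d$ with $N_d(A)\neq0$ that contributes to the rank.
\end{remark}

\end{document}
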